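\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\gamma}

\begin{document}
\title[Points near an exponential curve and perfect powers]{Algebraic points near an exponential curve, with applications to perfect powers in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \textit{Mathematics Subject Classification.} Primary 11D61, 11J86; Secondary 11N25.\\
\textit{Keywords and phrases.} Perfect powers, short intervals, simultaneous linear forms in logarithms, interpolation determinants}

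\begin{abstract}
Loxton showed in 1986 that the interval $[N,N+\sqrt N]$ contains at most $\exp(40\sqrt{\log\log N\log\log\log N})$ perfect powers. The later works of Bernstein and Stewart left the shape of this bound unchanged. We replace it by $O(\log\log N)$. More generally, the number of primes $p$ for which a $p$-th power lies within $x^{1-\delta}$ of $x$ is shown to be $O(\delta^{-1}\log\log x)$. For fixed $\delta$ this is best possible up to a factor $\log\log\log x$. The proof rests on an estimate for the number of algebraic points close to an exponential curve. Its extension to several variables gives a lower bound for $t$ simultaneous linear forms in $n$ logarithms with the constant $n^{O(n/t)}$, where Loxton's has $n^{O(n)}$.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
In 1844, Catalan asked whether $8$ and $9$ are the only perfect powers that differ by one. Tijdeman \cite{tijdeman} proved that there are finitely many such pairs, and Mih\u{a}ilescu \cite{mihailescu} gave the complete answer. Pillai's conjecture that the gaps between perfect powers tend to infinity is still open, and so it is natural to ask how many perfect powers can crowd into one short interval. A survey of these questions is given by Waldschmidt \cite{pillai}.

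Throughout, a perfect power is an integer $a^p$ with $a\geq2$ an integer and $p$ a prime. Let $\nu(N)$ be the number of perfect powers in $[N,N+\sqrt N]$. This interval is too short to hold two powers with the same exponent, so that $\nu(N)=O(\log N)$ trivially. Turk \cite{turk} improved this to $O(\sqrt{\log N})$. Loxton \cite{loxton} then obtained, for $N\geq16$,
\begin{equation}\label{loxbound}
\nu(N)\leq\exp\left(40\sqrt{\log\log N\log\log\log N}\right).
\end{equation}
A gap in his argument was filled by Bernstein \cite{bernstein}, who needed a result of this kind to analyze an algorithm for recognizing perfect powers. Stewart \cite{stewart} replaced $40$ by $30$ for large $N$, and conjectured that $\nu(N)\leq3$ from some point on. As far as we know, no bound of smaller order has appeared.

To see where the shape of \eqref{loxbound} comes from, let $\alpha_1,\dots,\alpha_n$ be multiplicatively independent elements of a number field of degree $D$, of heights at most $A_1,\dots,A_n$, and put $\Omega=\log A_1\cdots\log A_n$. Consider $t$ linearly independent forms
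\begin{equation}\label{forms}
\Lambda_j=b_{j1}\log\alpha_1+\cdots+b_{jn}\log\alpha_n\qquad(1\leq j\leq t),
\end{equation}
with integer coefficients of absolute value at most $B$. Ramachandra \cite{ramachandra} observed that Baker's method gives more for several forms than for one. Loxton's version of this principle \cite{loxton} is
\begin{equation}\label{loxforms}
\log\max_j|\Lambda_j|>-(16nD)^{200n}(\Omega\log\Omega)^{1/t}\log(B\Omega).
\end{equation}
Now $n$ powers $a_i^{p_i}$ close to $N$ give $n-1$ small forms $p_i\log a_i-p_n\log a_n$. When \eqref{loxforms} applies, it shows that the least of the $p_i$ is at most about $n^{O(n)}(\log N)^{1/n}$, and balancing the two factors produces \eqref{loxbound}. The obstacle is thus the dependence on $n$. The more general estimates of Philippon and Waldschmidt \cite{pw} and of Gaudron \cite{gaudron} do not remove it.

We have two aims. The first is to reduce \eqref{loxbound} to $O(\log\log N)$. If each $a_i$ is very close to $N^{1/p_i}$, then
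\begin{equation*}
a_1^{\lambda_1}\cdots a_m^{\lambda_m}\quad\text{is very close to}\quad N^{\lambda_1/p_1+\cdots+\lambda_m/p_m}.
\end{equation*}
Hence $m$ perfect powers produce at least $2^m$ rational points near the single curve $y=N^z$. We bound the number of such points by an argument in the plane, in which $m$ plays no part. The second aim is to carry the argument over to several variables, and so to obtain an estimate of the type \eqref{loxforms} whose constant is polynomial in $n$ when $t$ is proportional to $n$.

The tools are classical, and we claim no novelty for them. We use Schneider's method in the form of Laurent's interpolation determinants \cite{laurent}, which is closely related to the determinant method of Bombieri and Pila \cite{bp}. The zero estimate in the plane follows Nesterenko's argument in \cite{lmn}. The parameter $E$ below, which exploits the clustering of points, goes back to Shorey \cite{shorey}. In several variables we follow Waldschmidt's treatment of linear forms in logarithms \cite{waldschmidt} and use Philippon's zero estimate \cite{philippon}.

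In what follows, $\F\subset\C$ is a number field of degree $D$, $h$ is the absolute logarithmic Weil height, and $\|\cdot\|$ is the maximum norm. A set of pairs $(u,\g)$ is called \emph{separated} if its elements have distinct first components and also distinct second components.

\section{Main Results}\label{mr}
We begin with the estimate for points near an exponential curve.

\begin{theorem}\label{curve}
Let $\xi\in\C$, and let $E,Q,H,U$ be real numbers such that
\begin{equation}\label{curvehyp}
e\leq E\leq Q,\qquad H\geq\log E,\qquad Q|\xi|\leq DH,\qquad U\geq2\cdot10^4D^2H\frac{\log Q}{\log E}.
\end{equation}
Let $\cP\subset\Z\times\F^*$ be a separated set whose elements $(u,\g)$ satisfy
\begin{equation*}
|u|\leq Q,\qquad h(\g)\leq H,\qquad|\g e^{-u\xi}-1|\leq e^{-U}.
\end{equation*}
Then $|\cP|\leq EU$.
\end{theorem}

For $D=1$, $E=e$ and the least admissible $U$, the bound is $O(H\log Q)$. The points $(u,2^u)$ show that it cannot be $o(H)$.

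For $x\geq16$ and $0<\delta\leq1$, define
\begin{equation*}
\cE(x,\delta):=\left\{p\text{ prime}:|a^p-x|\leq x^{1-\delta}\text{ for some integer }a\geq2\right\}.
\end{equation*}
Our principal result is the following.

\begin{theorem}\label{exponents}
For all $x\geq16$ and $0<\delta\leq1$,
\begin{equation}\label{count}
|\cE(x,\delta)|\leq3\cdot10^6\,\delta^{-1}\log\log x.
\end{equation}
Moreover, if $\delta$ and $A>1$ are fixed, then as $x\to\infty$,
\begin{equation}\label{product}
\prod_{\substack{p\in\cE(x,\delta)\\p>(\log\log x)^A}}p\leq(\log x)^{\frac{A}{A-1}+o(1)}.
\end{equation}
\end{theorem}

\begin{remark}\label{sharp}
If $x=2^B$, then $\cE(x,\delta)$ contains every prime factor of $B$. When $B$ is the product of the first $m$ primes, we have $m\sim\log\log x/\log\log\log x$. So for fixed $\delta$, \eqref{count} is best possible up to a factor $\log\log\log x$. When $B$ is a large prime, the product in \eqref{product} is at least $\log x/\log2$. So the exponent there, which tends to $1$ as $A\to\infty$, cannot be taken below $1$.
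\end{remark}

The improvement of \eqref{loxbound} is an immediate consequence.

\begin{corollary}\label{loxcor}
For $N\geq16$,
\begin{equation*}
\nu(N)\leq6\cdot10^6\log\log N.
\end{equation*}
More generally, for $k\geq2$, the interval $[N,N+N^{1-1/k}]$ contains at most $3\cdot10^6k\log\log N$ perfect powers $a^p$ with $p\geq k$.
\end{corollary}

For large exponents we obtain asymptotically the same bound as holds for the exponents of a single integer.

\begin{corollary}\label{largecor}
Fix $\delta$, and let $y=y(x)$ satisfy $\log y/\log\log\log x\to\infty$ as $x\to\infty$. Then $\cE(x,\delta)$ has at most $(1+o(1))\log\log x/\log y$ elements greater than $y$.
\end{corollary}

The next result bounds, in effect, the total number of leading digits that $x$ shares with its nearest square, cube, fifth power, and so on. A sum of this kind, weighted by $\log p$, governs the running time of Bernstein's algorithm \cite{bernstein}.

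\begin{corollary}\label{digitcor}
Let $d_p(x):=\max(1,\min_{a\geq2}|a^p-x|)$. For $x\geq16$,
\begin{equation*}
\sum_p\log^+\frac{x}{d_p(x)}\ll\log x\,(\log\log x)^2.
\end{equation*}
\end{corollary}

Section \ref{prelim} collects two zero estimates and a criterion for points to lie on a hypersurface. Theorems \ref{curve} and \ref{exponents} are established in Sections \ref{proof1} and \ref{proof2}, and the three corollaries in Section \ref{cors}. In Section \ref{several} we extend Theorem \ref{curve} to several variables and deduce the bound for simultaneous linear forms, Corollary \ref{formscor}. Section \ref{cr} discusses what remains open.

\section{Zero estimates and interpolation determinants}\label{prelim}
The first lemma is of the type used in \cite{lmn}.

\begin{lemma}\label{zero1}
Let $K,L$ be positive integers and let $\Sigma\subset\C\times\C^*$ be a separated set with $KL$ elements. Suppose that $P\in\C[Z,Y]$ has $\deg_ZP<K$ and $\deg_YP<L$, and that $P(u+u',\g\g')=0$ for all $(u,\g),(u',\g')\in\Sigma$. Then $P=0$.
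\end{lemma}

\begin{proof}
Otherwise write $P=\sum_{j=1}^sP_j(Z)Y^{\ell_j}$, with $1\leq s\leq L$, distinct $\ell_j<L$ and non-zero $P_j$. The set $\Sigma$ has at least $L$ distinct second components. By Vandermonde's theorem we can therefore choose $(u_i,\g_i)\in\Sigma$, $1\leq i\leq s$, with $\det(\g_i^{\ell_j})\neq0$. Put
\begin{equation*}
R(Z):=\det\left(P_j(Z+u_i)\g_i^{\ell_j}\right)_{1\leq i,j\leq s}.
\end{equation*}
Its leading coefficient is $\det(\g_i^{\ell_j})$ times the product of the leading coefficients of the $P_j$. Thus $R\neq0$ and $\deg R\leq L(K-1)$. For each $(u,\g)\in\Sigma$, however, the matrix at $Z=u$ annihilates the non-zero vector $(\g^{\ell_j})_j$. So $R$ has $KL$ zeros, a contradiction.
\end{proof}

In several variables we need the following special case of Philippon's theorem \cite{philippon}; see also \cite[Theorem 5.1]{waldschmidt}. It is used only in Section \ref{several}. Sums are taken in the group $\C^r\times\C^*$.

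\begin{lemma}\label{zero2}
Let $\Sigma\subset\C^r\times\C^*$ be a finite set containing $(0,1)$. Suppose that a non-zero polynomial, of total degree at most $K$ in the first $r$ variables and of degree at most $L$ in the last, vanishes at all sums of $r+1$ elements of $\Sigma$. Then there is a linear subspace $\cV\subset\C^r$, of dimension $v$ say, for which one of the following holds:
\begin{enumerate}
\item[(i)] $\Sigma$ meets at most $2(r+1)LK^{r-v}$ cosets of $\cV\times\{1\}$;
\item[(ii)] $v<r$, and $\Sigma$ meets at most $\frac{r+1}{v+1}K^{r-v}$ cosets of $\cV\times\C^*$.
\end{enumerate}
\end{lemma}

We also need Liouville's inequality \cite[Proposition 3.14]{waldschmidt}. Let $f\in\Z[Y_1,\dots,Y_S]$ have degree at most $L$ in each variable, and let $|f|_1$ be the sum of the absolute values of its coefficients. If $\omega_j\in\F$ and $f(\omega_1,\dots,\omega_S)\neq0$, then
\begin{equation}\label{liouville}
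\log|f(\omega_1,\dots,\omega_S)|\geq-(D-1)\log|f|_1-DL\sum_{j=1}^Sh(\omega_j).
\end{equation}

\begin{lemma}\label{det}
Let $r,K,L$ be positive integers, $E\geq e$, $R\geq1$ and $\psi_0\in\C$, and let $\psi$ be a linear form on $\C^r$. Suppose that the elements $(z,\omega)$ of a set $\cZ\subset\Z^r\times\F^*$ satisfy
\begin{equation*}
E\|z\|\leq R,\qquad|\psi_0|+E|\psi(z)|\leq V,\qquad h(\omega)\leq H_0,\qquad|\omega e^{-\psi_0-\psi(z)}-1|\leq\varepsilon,
\end{equation*}
where $2L\varepsilon\leq E^{-KL}$ and
\begin{equation}\label{detcond}
\frac12\left(\frac{KL}{r}-1\right)\log E>DK\log((r+1)R)+L(V+DH_0+D).
\end{equation}
Then some non-zero polynomial, of total degree less than $K$ in $z$ and of degree less than $L$ in $\omega$, vanishes on $\cZ$.
\end{lemma}

\begin{proof}
The monomials $z^k\omega^\ell$ with $|k|<K$ and $0\leq\ell<L$ are $S:=L\binom{K+r-1}{r}$ in number. Put $\mu:=\binom{K+r-2}{r-1}$ and $\sigma:=S/\mu=L(K+r-1)/r$. Then
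\begin{equation}\label{sigma}
\frac{KL}{r}\leq\sigma\leq KL,\qquad S\leq L(r+1)^K.
\end{equation}
If the conclusion fails, there are points $(z_j,\omega_j)\in\cZ$, $1\leq j\leq S$, such that
\begin{equation*}
\Delta:=\det\left(z_j^k\omega_j^\ell\right)_{(k,\ell),\,j}\neq0.
\end{equation*}
Viewed as a polynomial $f$ in the $\omega_j$, this determinant has $|f|_1\leq S!\,R^{KS}$. Hence by \eqref{liouville},
\begin{equation}\label{lower}
\frac1S\log|\Delta|\geq-(D-1)(\log S+K\log R)-DLH_0.
\end{equation}

For an upper bound, let $f_{k\ell}(z):=z^ke^{\ell(\psi_0+\psi(z))}$ and $M:=R^Ke^{LV}$. Then $|f_{k\ell}(wz_j)|\leq M$ for $|w|\leq E$. Since $(1+\varepsilon)^L-1\leq2L\varepsilon\leq E^{-\sigma}$, we have
\begin{equation*}
z_j^k\omega_j^\ell=f_{k\ell}(z_j)+\varepsilon_{k\ell j},\qquad|\varepsilon_{k\ell j}|\leq ME^{-\sigma}.
\end{equation*}
By multilinearity, $\Delta=\sum_I\Delta_I(1)$, where $I$ runs over the $2^S$ sets of row indices. Here $\Delta_I(w)$ is the determinant with entries $f_{k\ell}(wz_j)$ in the rows belonging to $I$ and $\varepsilon_{k\ell j}$ in the other rows.

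Choose linear coordinates $y_1,\dots,y_r$ on $\C^r$ such that $\psi$ is a multiple of $y_r$. Every monomial in the Taylor series of $f_{k\ell}$ has degree less than $K$ in $y_1,\dots,y_{r-1}$. Therefore, for each $d$, the homogeneous parts of degree $d$ of all the $f_{k\ell}$ span a space of dimension at most $\mu$.

Let $|I|=m$, and expand each row belonging to $I$ into homogeneous parts. A term vanishes as soon as more than $\mu$ of these rows have the same degree. It follows that $\Delta_I$ has at $w=0$ a zero of order at least
\begin{equation*}
\sum_{i=0}^{m-1}\left\lfloor\frac i\mu\right\rfloor\geq\frac{m(m-\mu)}{2\mu}.
\end{equation*}
On the circle $|w|=E$ we have $|\Delta_I(w)|\leq S!\,M^SE^{-\sigma(S-m)}$. Moreover,
\begin{equation*}
\frac{m(m-\mu)}{2\mu}+\sigma(S-m)\geq\frac{S(\sigma-1)}{2}\qquad(0\leq m\leq S).
\end{equation*}
Schwarz's lemma thus gives $|\Delta_I(1)|\leq S!\,M^SE^{-S(\sigma-1)/2}$. Summing over $I$, we find that
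\begin{equation}\label{upper}
\frac1S\log|\Delta|\leq\log(2S)+K\log R+LV-\frac{\sigma-1}{2}\log E.
\end{equation}
By \eqref{sigma} and $\log(2L)\leq L$, we have $\log2+D\log S\leq DL+DK\log(r+1)$. So \eqref{sigma}, \eqref{lower} and \eqref{upper} together contradict \eqref{detcond}.
\end{proof}

\section{Proof of Theorem \ref{curve}}\label{proof1}
Define
\begin{equation*}
L:=\left\lceil64D\frac{\log Q}{\log E}\right\rceil\leq65D\frac{\log Q}{\log E},\qquad K:=\left\lfloor\frac{U}{2L\log E}\right\rfloor.
\end{equation*}
From \eqref{curvehyp}, $U\geq2\cdot10^4D^2\log Q\geq2L\log E$. Hence $K\geq1$ and
\begin{equation}\label{kl}
\frac U4\leq KL\log E\leq\frac U2.
\end{equation}

Suppose that $|\cP|>EU$. The interval $[-Q,Q]$ is covered by at most $2E$ intervals of length $2Q/E$. One of them contains the first components of more than $U/2\geq KL$ elements of $\cP$. Let $\Sigma$ consist of $KL$ of these elements, let $u_0$ be the least of their first components, and put
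\begin{equation*}
\cZ:=\left\{(u+u'-2u_0,\g\g'):(u,\g),(u',\g')\in\Sigma\right\}.
\end{equation*}
The first components of $\cZ$ lie in $[0,4Q/E]$. We apply Lemma \ref{det} with $r=1$ and
\begin{equation*}
\psi_0=2u_0\xi,\quad\psi(z)=\xi z,\quad R=4Q,\quad V=6DH,\quad H_0=2H,\quad\varepsilon=3e^{-U}.
\end{equation*}
By \eqref{kl}, $2L\varepsilon\leq3Ue^{-U}\leq e^{-U/2}\leq E^{-KL}$.

It remains to verify \eqref{detcond}, whose right-hand side is at most $DK\log(8Q)+9DHL$. Since $Q\geq e$,
\begin{equation*}
DK\log(8Q)\leq4DK\log Q\leq\tfrac1{16}KL\log E,
\end{equation*}
while \eqref{curvehyp} and \eqref{kl} give
\begin{equation*}
9DHL\leq585D^2H\frac{\log Q}{\log E}\leq\frac U{32}\leq\tfrac18KL\log E.
\end{equation*}
The left-hand side of \eqref{detcond} is at least $\frac14KL\log E$, so the condition holds.

Consequently a non-zero polynomial $P$ with $\deg_ZP<K$ and $\deg_YP<L$ vanishes on $\cZ$. The polynomial $P(Z-2u_0,Y)$ then contradicts Lemma \ref{zero1}. \qed

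\section{Proof of Theorem \ref{exponents}}\label{proof2}
Write
\begin{equation*}
T:=\log x>e,\qquad\tau:=\log\log x>1,\qquad c:=4\cdot10^4,\qquad\cE:=\cE(x,\delta).
\end{equation*}
Each $p\in\cE$ satisfies $2^p\leq2x$, and hence $p\leq2T$.

Both assertions of the theorem will follow from one inequality. Let $p_1,\dots,p_m$ be distinct elements of $\cE$ with product $B$, and suppose that
\begin{equation}\label{keyhyp}
e\leq E\leq B,\qquad c\log B\leq\delta T.
\end{equation}
We claim that
\begin{equation}\label{key}
\prod_{i=1}^m\left(1+\left\lfloor\frac{\eta p_i}{m}\right\rfloor\right)\leq ET,\qquad\text{where}\quad\eta:=\frac{\delta\log E}{c\log B}.
\end{equation}

By \eqref{keyhyp}, we have $\eta\leq1/c$, $\eta T\geq\log E\geq1$ and $x^{-\delta}\leq B^{-c}$. Choose integers $a_i\geq2$ with $|a_i^{p_i}-x|\leq x^{1-\delta}$. Then $|p_i\log a_i-T|\leq2x^{-\delta}$. To each integer vector $\lambda$ with $0\leq\lambda_i\leq\eta p_i/m$ attach the integers
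\begin{equation*}
u:=\sum_{i=1}^m\lambda_i\frac B{p_i}\in[0,\eta B],\qquad\g:=\prod_{i=1}^ma_i^{\lambda_i}.
\end{equation*}
With $\xi:=T/B$,
\begin{equation}\label{close}
|\log\g-u\xi|\leq\sum_{i=1}^m\frac{\lambda_i}{p_i}\,|p_i\log a_i-T|\leq2\eta x^{-\delta}.
\end{equation}
In particular, $|\g e^{-u\xi}-1|\leq x^{-\delta}$ and $h(\g)=\log\g\leq2\eta T$.

Since $\lambda_i<p_i$, the residue of $u$ modulo $p_i$ determines $\lambda_i$. So distinct vectors give distinct $u$. They also give distinct $\g$, by \eqref{close} and the inequalities $\xi>1/B>4\eta x^{-\delta}$. Thus the pairs $(u,\g)$ form a separated set, and its cardinality is the product in \eqref{key}.

If $\eta B<E$, this cardinality is at most $E+1\leq ET$. Otherwise Theorem \ref{curve} applies with $D=1$, $Q=\eta B$, $H=2\eta T$ and $U=\delta T$, because $Q\xi\leq H$ and
\begin{equation*}
2\cdot10^4H\frac{\log Q}{\log E}\leq c\eta T\frac{\log B}{\log E}=U.
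\end{equation*}
It bounds the cardinality by $E\delta T$. This proves \eqref{key}.

We now prove \eqref{count}. Define $y_0>e$ by
\begin{equation*}
\frac{y_0}{\log y_0}=\frac{32c\tau}{\delta},
\end{equation*}
and note that $\log y_0\geq4$. By Chebyshev's estimate, the number of primes up to $y_0$ is at most
\begin{equation}\label{small}
\frac{2y_0}{\log y_0}=\frac{64c\tau}{\delta}.
\end{equation}
We may therefore assume that $\cE$ has an element greater than $y_0$. Then $y_0<2T$, so that
\begin{equation}\label{room}
\delta T>16c\tau\log y_0.
\end{equation}

Suppose first that $\cE\cap(y_0,y_0^2]$ contains $m=\lceil3\tau\rceil\leq4\tau$ primes. Their product satisfies $B\geq2^m>T^2$ and $\log B\leq8\tau\log y_0$. By \eqref{room}, the conditions \eqref{keyhyp} hold with $E=T$. For this choice,
\begin{equation*}
\frac{\eta p_i}{m}\geq\frac{\delta}{8c\log y_0}\cdot\frac{y_0}{4\tau}=1,
\end{equation*}
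and \eqref{key} gives $2^m\leq T^2$, which is false. Hence
\begin{equation}\label{middle}
|\cE\cap(y_0,y_0^2]|<3\tau.
\end{equation}

Next let $y\geq y_0^2$, and suppose that $\cE\cap(y,y^2]$ contains $m=\lfloor4\tau/\log y\rfloor+1\leq2\tau$ primes. Then $\log y\leq\log(2T)\leq2\tau$, and their product satisfies
\begin{equation*}
B>y^m>T^4,\qquad\log B\leq2m\log y\leq8\tau+2\log y\leq12\tau.
\end{equation*}
Again \eqref{keyhyp} holds with $E=T$, and now
\begin{equation*}
\frac{\eta p_i}{m}\geq\frac{\delta}{12c}\cdot\frac{y}{2\tau}\geq\frac y{y_0}\geq\sqrt y.
\end{equation*}
So \eqref{key} gives $y^{m/2}\leq T^2$, which is false as well. Thus $|\cE\cap(y,y^2]|\leq4\tau/\log y$. Summing over $y=y_0^{2^j}$, $j\geq1$, we obtain
\begin{equation}\label{large}
|\cE\cap(y_0^2,\infty)|\leq\frac{4\tau}{\log y_0}\leq\tau.
\end{equation}
From \eqref{small}, \eqref{middle} and \eqref{large}, $|\cE|\leq(64c+4)\tau/\delta$, and \eqref{count} follows.

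To prove \eqref{product}, fix $0<\epsilon<1$ and put $\rho:=(1+\epsilon)A/(A-1)$. Suppose that the product in \eqref{product} exceeds $T^\rho$. Among its factors choose a minimal set $p_1,\dots,p_m$ whose product $B$ exceeds $T^\rho$. Then $B\leq2T^{\rho+1}\leq T^{\rho+2}$. For large $x$, the conditions \eqref{keyhyp} hold with $E=T^\epsilon$, and
\begin{equation*}
\eta\geq\frac{\delta\epsilon}{c(\rho+2)},\qquad m\leq\frac{(\rho+2)\tau}{A\log\tau}.
\end{equation*}
Hence $\eta/m\geq1/\tau$ once $x$ is large enough. Since $p_i>\tau^A$, it follows that $\eta p_i/m\geq p_i^{1-1/A}$. The product in \eqref{key} therefore exceeds $B^{1-1/A}>T^{1+\epsilon}=ET$, a contradiction. As $\epsilon$ is arbitrary, \eqref{product} follows. \qed

\section{Proofs of Corollaries of Theorem \ref{exponents}}\label{cors}
\begin{proof}[Proof of Corollary \ref{loxcor}]
If $p\geq k$ and $a^p\geq N$, then
\begin{equation*}
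(a+1)^p-a^p>pa^{p-1}\geq2N^{1-1/p}>N^{1-1/k}.
\end{equation*}
So each prime $p\geq k$ accounts for at most one power in $[N,N+N^{1-1/k}]$. Every prime that does account for one belongs to $\cE(N,1/k)$, and \eqref{count} gives the general assertion. The case $k=2$ is the bound for $\nu(N)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{largecor}]
Let $m$ be the number of elements in question, and fix $A>1$. For large $x$ we have $y>(\log\log x)^A$, and \eqref{product} gives $m\log y\leq(A/(A-1)+o(1))\log\log x$. Now let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{digitcor}]
For $0<\delta\leq1$, we have $p\in\cE(x,\delta)$ if and only if $d_p(x)\leq x^{1-\delta}$. With $T$ and $\tau$ as in Section \ref{proof2}, this shows that
\begin{equation*}
\sum_p\log^+\frac{x}{d_p(x)}=T\int_0^1|\cE(x,\delta)|\,d\delta.
\end{equation*}
Use $|\cE(x,\delta)|\leq2T$ for $\delta\leq1/T$, and \eqref{count} for larger $\delta$. The integral is then at most $2+3\cdot10^6\tau^2$.
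\end{proof}

\section{Extension of Theorem \ref{curve} to several variables}\label{several}
Theorem \ref{curve} assumes no additive structure on $\cP$. If this generality is kept in higher dimensions, the subgroups that arise in the zero estimate can be handled by induction, with no increase in the constants.

\begin{theorem}\label{hyper}
Let $1\leq r<n$ be integers, let $Q,H\geq1$, and let $\phi$ be a linear form on $\C^r$. Let $K$ and $L$ be integers with
\begin{equation}\label{hyperhyp}
K\geq54n^2DH,\qquad L\geq6nD\log(6n^2Q).
\end{equation}
Let $\cP\subset\Z^r\times\F^*$ be a separated set whose elements $(u,\g)$ satisfy
\begin{equation*}
\|u\|\leq Q,\qquad h(\g)\leq H,\qquad|\phi(u)|\leq DH,\qquad|\g e^{-\phi(u)}-1|\leq e^{-2KL}.
\end{equation*}
Then $|\cP|\leq2(r+1)LK^r$.
\end{theorem}

\begin{proof}
We show by induction on $s\leq r$ that if the first components of $\Sigma\subset\cP$ lie in an affine subspace $\mathcal A$ of dimension $s$, then $|\Sigma|\leq2(s+1)LK^s$. This is clear for $s=0$.

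Let $s\geq1$ and fix $(u_0,\g_0)\in\Sigma$. Some projection $\pi$ onto $s$ of the coordinates is bijective on $\mathcal A$. There is then a linear form $\psi$ on $\C^s$ with $\phi(u)-\phi(u_0)=\psi(\pi(u-u_0))$ for $u\in\mathcal A$. Put
\begin{equation*}
\cZ:=\left\{\left(\sum_{i=1}^{s+1}\pi(u_i-u_0),\ \prod_{i=1}^{s+1}\g_i\right):(u_i,\g_i)\in\Sigma\right\}\subset\Z^s\times\F^*.
\end{equation*}
Recalling that $s+1\leq n$, we apply Lemma \ref{det} in dimension $s$ with $E=e$ and
\begin{equation*}
\psi_0=(s+1)\phi(u_0),\quad R=6nQ,\quad V=7nDH,\quad H_0=nH,\quad\varepsilon=2ne^{-2KL}.
\end{equation*}
We have $2L\varepsilon\leq KLe^{-2KL}\leq e^{-KL}$. By \eqref{hyperhyp}, the right-hand side of \eqref{detcond} is at most
\begin{equation*}
DK\log(6n^2Q)+9nDHL\leq\frac{KL}{3n}<\frac12\left(\frac{KL}{s}-1\right).
\end{equation*}
So a non-zero polynomial $P(Z,Y)$, of degrees less than $K$ and $L$, vanishes on $\cZ$. Then $P(Z,\g_0^{s+1}Y)$ vanishes at all sums of $s+1$ elements of
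\begin{equation*}
\Sigma':=\{(\pi(u-u_0),\g/\g_0):(u,\g)\in\Sigma\},
\end{equation*}
and Lemma \ref{zero2} applies to $\Sigma'$.

In case (i), the elements of $\Sigma'$ lie in different cosets because their second components are distinct. Hence $|\Sigma|\leq2(s+1)LK^s$. In case (ii), the first components of $\Sigma$ lie in at most $\frac{s+1}{v+1}K^{s-v}$ affine subspaces of dimension $v<s$. By the induction hypothesis each of these accounts for at most $2(v+1)LK^v$ elements, and the same bound results.
\end{proof}

We can now give the counterpart of \eqref{loxforms}.

\begin{corollary}\label{formscor}
Let $\alpha_1,\dots,\alpha_n\in\F^*$ be multiplicatively independent, and fix any determinations of their logarithms. Let
\begin{equation*}
\log A_i\geq\max\left(h(\alpha_i),\frac{|\log\alpha_i|}{D},1\right),\qquad\Omega:=\prod_{i=1}^n\log A_i.
\end{equation*}
Let $1\leq t<n$ and $B\geq2$, and let $(b_{ji})$ be a $t\times n$ integer matrix of rank $t$ with $|b_{ji}|\leq B$. Then the forms \eqref{forms} satisfy
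\begin{equation}\label{newforms}
\log\max_j|\Lambda_j|>-(110n^3D)^{3+n/t}\,\Omega^{1/t}\left(\log(nDB\Omega)\right)^{1+1/t}.
\end{equation}
\end{corollary}

\begin{proof}
Put $r:=n-t$, $W:=\log(nDB\Omega)>1$ and $C:=110n^3D$, and define in turn
\begin{gather*}
L:=\lceil200n^2DW\rceil,\qquad H:=C^{n/t}(L\Omega)^{1/t},\qquad K:=\lceil54n^2DH\rceil,\\
Q:=H(nB)^t,\qquad U:=2KL.
\end{gather*}
Since $n\geq2$, we have $\log C\leq10W$, $\log L\leq11W$ and $\log(6n^2)\leq5W$. Therefore $\log(6n^2Q)\leq(11n+17)W\leq20nW$, and \eqref{hyperhyp} holds. Also,
\begin{equation*}
2U\leq4\cdot55\cdot201\,n^4D^2W\,C^{n/t}(201n^2DW\Omega)^{1/t}\leq C^{3+n/t}\,\Omega^{1/t}W^{1+1/t}.
\end{equation*}
So it suffices to derive a contradiction from the assumption $\Lambda:=\max_j|\Lambda_j|\leq e^{-2U}$.

Renumber so that the last $t$ columns of $(b_{ji})$ have determinant $\Delta_0\neq0$, and let $\phi(u):=\Delta_0^{-1}\sum_{k=1}^ru_k\log\alpha_k$. There are vectors $\beta_1,\dots,\beta_n\in\Z^r$ with
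\begin{equation*}
\|\beta_i\|\leq(nB)^t,\qquad|\log\alpha_i-\phi(\beta_i)|\leq(nB)^t\Lambda.
\end{equation*}
For $i\leq r$ take $\Delta_0$ times the $i$-th unit vector, and for $i>r$ use Cramer's rule.

To each integer vector $\lambda$ with $0\leq\lambda_i\leq H/(2n\log A_i)$ attach $u:=\sum\lambda_i\beta_i$ and $\g:=\prod\alpha_i^{\lambda_i}$. Then $\|u\|\leq Q$, $h(\g)\leq H/2$ and $|\sum\lambda_i\log\alpha_i|\leq DH/2$. As $\log(2Q)\leq U$, we also have
\begin{equation}\label{close2}
\left|\sum_{i=1}^n\lambda_i\log\alpha_i-\phi(u)\right|\leq\frac{Q\Lambda}{2}\leq\frac{e^{-U}}{4}.
\end{equation}
Thus $|\phi(u)|\leq DH$ and $|\g e^{-\phi(u)}-1|\leq e^{-U}$.

By multiplicative independence, distinct vectors $\lambda,\lambda'$ give distinct numbers $\g,\g'$. If they gave the same $u$, then \eqref{close2} would imply $|\g/\g'-1|\leq e^{-U}$, whereas \eqref{liouville} gives $|\g/\g'-1|\geq2^{1-D}e^{-DH}>e^{-U}$. The pairs $(u,\g)$ therefore form a separated set satisfying the hypotheses of Theorem \ref{hyper}. Its cardinality exceeds
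\begin{equation*}
\frac{H^n}{(2n)^n\Omega}=(55n^2D)^nH^rL\geq55n^2D\,K^rL>2(r+1)LK^r,
\end{equation*}
which contradicts that theorem.
\end{proof}

\begin{remark}
If $t\geq\epsilon n$ for a fixed $\epsilon>0$, the constant in \eqref{newforms} is polynomial in $n$ and $D$. Compared with \eqref{loxforms}, the dependence on $B$ is weaker by a factor of about $(\log B)^{1/t}$, which is bounded once $t\geq\log\log B$. For $t=1$, Matveev's theorem \cite{matveev} is stronger.
\end{remark}

\section{Concluding Remarks}\label{cr}
Corollary \ref{loxcor} does not prove that $\nu(N)$ is bounded, and Stewart's conjecture remains open. Our argument counts exponents and never uses the fact that the powers are distinct. Remark \ref{sharp} shows that no argument with this feature can do better than $\log\log N/\log\log\log N$.

We expect that for fixed $\delta$ the maximal order of $|\cE(x,\delta)|$ is $\log\log x/\log\log\log x$. By \eqref{product}, the exponents above $(\log\log x)^{1+\epsilon}$ contribute no more than a constant multiple of this, and the same is trivially true of those below $\log\log x$. Only the primes between these two limits are in question. The loss in that range comes from the division by $m$ in \eqref{key}.

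It would be interesting to know whether the factor $n^{O(n/t)}$ in \eqref{newforms} can be reduced to $n^{O(1)}e^{O(n/t)}$, as Matveev's bound for a single form suggests. One may also look for a $p$-adic analogue of Theorem \ref{curve}. This would bear on the number of perfect powers in a single residue class to a large modulus.

\end{document}
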